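\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Def}[Th]{Definition}

\def\le{\leqslant} \def\ge{\geqslant}
\def\eps{\varepsilon}
\def\C{\mathbb{C}} \def\D{\mathbb{D}} \def\T{\mathbb{T}}

\title{Computability of the Julia set. Siegel disks and Herman rings.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for almost every rotation number the Julia set of a quadratic polynomial with a Siegel disk is computable in polynomial time. The same holds for cubic Blaschke products with a Herman ring. The proof rests on a result valid for every rational map: the $N$-th iterate of a point can be computed in time polynomial in $\log N$ and $m$, as long as the derivative along the orbit stays between $2^{-m}$ and $2^m$.
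\end{abstract}

\section{Introduction.}

Rotation domains are the only obstruction to drawing Julia sets. A rational map without Siegel disks and Herman rings has a computable Julia set \cite{BBY07}. In contrast, the family
$$P_\theta(z)=e^{2\pi i\theta}z+z^2$$
contains Siegel polynomials with non-computable Julia sets \cite{BY06}, and others whose Julia sets have arbitrarily high complexity \cite{BBY06}.

Polynomial time algorithms have been found for hyperbolic maps \cite{Bra04,Ret05}, parabolic maps \cite{Bra06}, maps with nonrecurrent critical orbits \cite{D14}, the Feigenbaum map \cite{DY16} and Collet--Eckmann maps \cite{DY18}. None of these maps has a rotation domain. To our knowledge no Julia set with a rotation domain was known to be poly-time computable, not even the golden mean Siegel Julia set. We show that a typical one is.

For an irrational $\theta=[a_1,a_2,\ldots]\in(0,1)$ with convergents $p_k/q_k$, write $\theta\in\Theta$ if
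$$a_k=O(k^C)\ \text{ for some }C,\qquad\text{and}\qquad \log q_k=O(k).$$
The set $\Theta$ contains all numbers of bounded type and has full Lebesgue measure \cite{Kh}.

\medskip\noindent
{\bf Main Theorem.} {\it Let $\theta\in\Theta$. The Julia set of $f$ is computable in polynomial time in each of the following cases:
\begin{itemize}
\item[1)] $f$ is a quadratic polynomial with a cycle of Siegel disks, of any period, with rotation number $\theta$;
\item[2)] $f(z)=e^{2\pi i\tau}z^2\frac{z-a}{1-az}$ with $a>3$, and $f$ has rotation number $\theta$ on the unit circle, which then lies in a Herman ring.
\end{itemize}}

A point at distance $2^{-n}$ from the boundary of a rotation domain may need exponentially many iterations in $n$ to reveal on which side it lies. So these iterations cannot be carried out one by one. We give a way to skip them that works for every rational map and uses no knowledge of its dynamics.

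The rest of Section 1 fixes the definitions and states the general results. Section 2 is devoted to computing long iterations. In Section 3 we derive a criterion for poly-time computability of a Julia set. Section 4 contains estimates for $P_\theta$, and Section 5 completes the proof of the Main Theorem.

\subsection{Preliminaries on computability}
We use the standard model; see \cite{BY08,D14}. Let $d$ be the spherical distance and $U_r(z)$ the disk of radius $r$ around $z$. The Julia set $J_f$ is \emph{poly-time computable} if there is a Turing Machine (TM) which, given $n$ and a dyadic point $z$ with $O(n)$ digits, stops in time polynomial in $n$ and outputs
$$1\ \text{ if } d(z,J_f)\le 2^{-n-2},\qquad 0\ \text{ if } d(z,J_f)\ge 2^{-n-1}.$$
The machine has an oracle for the coefficients of $f$, and reading $m$ digits takes $m$ units of time. It may also use a finite amount of non-uniform information about $f$.

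Throughout, $f$ is a rational map of degree at least two. Let $C_f$ be its critical set and $P_f$ the closure of $\bigcup_{t\ge0}f^t(C_f)$. We write
$$z_t=f^t(z),\qquad D_t(z)=\|Df^t(z)\|,$$
with the spherical norm. Constants $C,c>0$ depend only on the map and may change from line to line. For small $\delta>0$, the symbol $\delta^*$ stands for a quantity of the form $\exp(-(\log\frac1\delta)^C)$. Products, powers and compositions of such quantities are bounded below by a quantity of the same form.

\subsection{Long iterations}
\begin{Th}\label{long}
For every rational map $f$ there is an oracle TM which, given a dyadic point $z$ and integers $N,m,n$ such that
$$2^{-m}\le D_t(z)\le 2^m\qquad(0\le t\le N),$$
computes $f^N(z)$ and $D_N(z)$ with precision $2^{-n}$. The running time is polynomial in $\log N$, $m$, $n$ and the length of $z$.
\end{Th}

Long iterations were previously computed in two special situations: near a parabolic point, from the power series \cite{Bra06}, and for the Feigenbaum map, from self-similarity \cite{DY16}. Our algorithm stores jumps of doubling lengths, an idea familiar from Gosper's algorithm for cellular automata \cite{Go}. The new point is that polynomially many stored jumps suffice. This follows from a distortion lemma (Lemma \ref{dist}) which involves only the points $f^{2^i}(c)$, $c\in C_f$, rather than the whole postcritical set.

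The following criterion reduces the computation of $J_f$ to two estimates.

\begin{Th}\label{criterion}
Suppose that every critical point of $f$ in the Fatou set converges to an attracting cycle, and that
\begin{itemize}
\item[{\rm(B)}] if $d(z,J_f)\ge\delta$, then $d(z_t,J_f)\ge\delta^*$ for all $t\ge0$.
\end{itemize}
If $f$ has a rotation domain, suppose also that
\begin{itemize}
\item[{\rm(R)}] if $x\in J_f$ and $f^N$ is injective on $U_\delta(x)$, then $N\le1/\delta^*$.
\end{itemize}
Then $J_f$ is poly-time computable.
\end{Th}

\subsection{The main results: rotation domains.}
Let $\Delta=\Delta_\theta$ be the Siegel disk of $P_\theta$. For $\theta\in\Theta$ its boundary is a Jordan curve through the critical point \cite{PZ}.

\begin{Def}
Let $R$ be a rotation domain of $f$ of period $s$. A component $\Gamma$ of $\partial R$ is \emph{of quadratic type $\theta$} if some quasiconformal map (of either orientation) from a neighborhood of $\Gamma$ onto a neighborhood of $\partial\Delta_\theta$ conjugates $f^s$ to $P_\theta$, takes $\Gamma$ to $\partial\Delta_\theta$, and matches the points of $R$ with the points of $\Delta_\theta$.
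\end{Def}

\begin{Th}\label{main}
Suppose that every boundary component of every rotation domain of $f$ is of quadratic type $\theta$ for some $\theta\in\Theta$. Suppose that every critical point either lies on one of these curves or converges to an attracting cycle. Then $J_f$ is poly-time computable.
\end{Th}

\subsection{Possible generalizations.}
Dudko \cite{D14} conjectured that almost every rational map of a given degree has a poly-time computable Julia set. We do not prove this conjecture. Theorem \ref{criterion} reduces it to a statement with no algorithms in it: it would suffice to show that almost every map has no parabolic points or rotation domains and satisfies (B).

Some condition on $\theta$ in the Main Theorem is necessary by \cite{BY06,BBY06}. We do not claim that $\Theta$ is optimal.

\section{Computing long iterations.}

\subsection{Preparatory steps and non-uniform information.}
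The only non-uniform information in this section is an integer bounding the constants that depend on $f$. Two facts follow from compactness and the local form of $f$.
\begin{itemize}
\item[(F1)] If $\delta=d(z,C_f)>0$, then $c\delta^{\deg f-1}\le D_1(z)\le C\delta$ and $f$ is injective on $U_{c\delta}(z)$. The branch of $f^{-1}$ taking $f(z)$ to $z$ is univalent on $U_{c\delta D_1(z)}(f(z))$ and omits $C_f$.
\item[(F2)] For $r\le1$, the set $f(U_r(z))$ contains the disk of radius $cr^{\deg f}$ around $f(z)$.
\end{itemize}
We use the Koebe theorems in the following form.
\begin{itemize}
\item[(K)] Let $g$ be univalent on $U_R(z)$, $R\le\frac1{10}$, and omit $C_f$. Put $\gamma=\|Dg(z)\|$. Then $g(U_R(z))\supset U_{c\gamma R}(g(z))$. If $d(\zeta,z)\le(1-\beta)R$, then
$$d(g(\zeta),g(z))\le C\beta^{-2}\gamma\,d(\zeta,z),\qquad c\beta^5\le\|Dg(\zeta)\|/\gamma\le C\beta^{-3}.$$
For $\beta\ge\frac12$ the last ratio is $1+O(d(\zeta,z)/R)$.
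\end{itemize}
To see this, note that $f$ has two distinct critical points. Rotate the sphere so that the one farther from $g(z)$ goes to $\infty$. Then $|g(z)|\le C$. Also $\gamma R\le C$, because the other critical point is omitted. Now apply the planar theorems.

Call a point $z$ \emph{$(\Lambda,N)$-regular} if $\Lambda^{-1}\le D_{t-s}(z_s)\le\Lambda$ for all $0\le s\le t\le N$. Fix a large integer $L$ and put
$$T=2^L,\qquad \eta=\frac1{10L}.$$
For a finite set $X$ and a number $\eps>0$ define
$$\omega(z)=d(z,X)+\eps,\qquad A_t(z)=D_t(z)\,\frac{\omega(z)}{\omega(z_t)}.$$
Then $\omega$ is $1$-Lipschitz and $A_{s+t}(z)=A_s(z)A_t(z_s)$.

\begin{Def}
Let $1\le k\le L$ and $\eps\le(\Lambda T)^{-4}$. The set $X$ is \emph{$(\Lambda,k)$-adequate} if for every $c\in C_f$ it contains a point within $\eps$ of $c$, and a point within $\eps$ of $f^{2^i}(c)$ for each $0\le i<k$ such that $f(c)$ is $(\Lambda T^{10},2^i-1)$-regular.
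\end{Def}

\subsection{A distortion lemma.}
The slowly decreasing radii in the next proof are in the spirit of Przytycki's shrinking neighborhoods \cite{Pr}.

\begin{Lm}\label{dist}
There is $b>0$ with the following property. Let $X$ be $(\Lambda,k)$-adequate, let $1\le t\le2^k$, and let $y$ be $(\Lambda,t)$-regular. Suppose that
$$rD_u(y)\le\omega(y_u)\qquad(0\le u<t).$$
Put $R=bL^{-2}rD_t(y)$. Then for $1\le\ell\le t$ the branch $g_\ell$ of $f^{-\ell}$ taking $y_t$ to $y_{t-\ell}$ is univalent on $U_R(y_t)$ and omits $C_f$.
\end{Lm}

\begin{proof}
Write $D_u=D_u(y)$, and put
$$R_\ell=2R\Big(1-\frac{\log_2\ell}{2L}\Big)\ge R,\qquad V_\ell=U_{R_\ell}(y_t).$$
These radii are small, since $rD_t\le C\omega(y_{t-1})$. We show by induction that $g_\ell$ is univalent on $V_\ell$ and omits $C_f$.

Let $\delta=d(y_{t-1},C_f)$. By regularity and (F1), $\delta\ge c/\Lambda\ge2\eps$, so $\omega(y_{t-1})\le2\delta$. Hence $R_1\le4bL^{-2}\delta D_1(y_{t-1})$, and (F1) gives the case $\ell=1$.

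Let $2^i<\ell\le2^{i+1}$. Consider the component of $f^{-1}(g_{\ell-1}(V_\ell))$ containing $y_{t-\ell}$. If it contains no critical point, the induction step is complete. Suppose that it contains $c\in C_f$. Then $\zeta=f^\ell(c)\in V_\ell$, and $f^j(c)=g_{\ell-j}(\zeta)$ for $1\le j<\ell$. We derive a contradiction in three steps.

First, $R_{\ell-1}-R_\ell\ge R/(LT)$. So (K) applies to $g_1,\ldots,g_{\ell-1}$ on $V_{\ell-1}$ with $\beta=1/(2LT)$. It shows that derivatives along $f(c),\ldots,f^{\ell-1}(c)$ differ from those along the orbit of $y$ by a factor at most $C\beta^{-8}\le T^{10}$. Since $\ell-2\ge2^i-1$, adequacy gives
\begin{equation}\label{e1}
d(f^{2^i}(c),X)\le\eps.
\end{equation}

Second, the same application of (K) shows that $g_{\ell-1}(V_\ell)$ lies within $CT^2r\Lambda$ of $y_{t-\ell+1}$. Its pullback contains a critical point, so by (F1) this radius is at least $c\Lambda^{-2}$. Thus $r\ge c\Lambda^{-3}T^{-2}$, and
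\begin{equation}\label{e2}
rD_u\ge c\Lambda^{-4}T^{-2}>4\eps\qquad(0\le u\le t).
\end{equation}

Third, put $\ell'=\ell-2^i$ and $u=t-\ell'<t$. Since $\ell'\le\ell/2$, we have $R_{\ell'}-R_\ell\ge R/L$. Apply (K) to $g_{\ell'}$ on $V_{\ell'}$ with $\beta=1/(2L)$. For small $b$ this gives
$$d(f^{2^i}(c),y_u)\le CL^2RD_u/D_t=Cb\,rD_u\le rD_u/4.$$
Together with (\ref{e1}) and (\ref{e2}) we get $\omega(y_u)\le rD_u/4+2\eps<rD_u$, contrary to the hypothesis.
\end{proof}

Put $\rho_0=b_1L^{-3}$, where $b_1>0$ is a small constant.

\begin{Lm}\label{forward}
Let $X$ be $(\Lambda,k)$-adequate, let $t\le2^k$, and let $y$ be $(\Lambda,t)$-regular. Suppose that $rD_u(y)\le2\omega(y_u)$ for $0\le u<t$. Then for each $u\le t$ the function $D_u$ varies by a factor at most $e^{\eta/4}$ on $U_{10\rho_0r}(y)$. If $r=\omega(y)$, then $\min\{A_u,2\}$ varies by a factor at most $e^\eta$ on this disk.
\end{Lm}

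\begin{proof}
Apply Lemma \ref{dist} with $r/2$ in place of $r$. By (K), each $\|Dg_\ell\|$ varies by a factor at most $e^{\eta/8}$ on $U_{c\eta R}(y_t)$. The image of this disk under $g_t$ contains $U_{10\rho_0r}(y)$ if $b_1$ is small. Since $f^u=g_{t-u}\circ g_t^{-1}$, the first claim follows.

Let $r=\omega(y)$ and let $w$ lie in the disk. Then
$$|\omega(w)-\omega(y)|\le10\rho_0\omega(y),\qquad|\omega(w_u)-\omega(y_u)|\le20\rho_0\omega(y)D_u(y).$$
So $1/A_u(w)$ is obtained from $1/A_u(y)$ by adding at most $20\rho_0$ in absolute value and multiplying by a factor between $e^{-\eta/3}$ and $e^{\eta/3}$. Hence $\max\{1/A_u,\frac12\}$ is within a factor $e^{\eta/2}$ of its value at $y$.
\end{proof}

\subsection{Construction of the jumps.}\label{jumps}
Fix a $(\Lambda,k)$-adequate set $X$ of dyadic points. Put
$$\rho_j=\rho_0e^{-10\eta j}\ge\rho_0/e,\qquad B_j(x)=U_{\rho_j\omega(x)}(x)\qquad(0\le j\le L).$$
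Choose a set $\mathcal N$ of dyadic points such that every $z$ is within $\frac12\eta\rho_L\omega(z)$ of $\mathcal N$. It suffices to take, for each $x\in X$ and each power of two $s\in[\eps,4]$, a grid of mesh $c\eta\rho_0s$ in $U_{2s}(x)$. So $\mathcal N$ has size polynomial in $|X|$, $L$ and $\log\frac1\eps$.

For $x\in\mathcal N$ and $j=0,\ldots,k-1$ we try to construct a \emph{jump $(x,j)$}. It consists of a time $\tau$ with $1\le\tau<2^{j+1}$ and the map $f^\tau$ restricted to $B_j(x)$, on which it is injective. We first describe the construction as if these maps could be stored exactly. Every numerical test below has a tolerance, and rounding is treated afterwards.

\medskip\noindent{\bf Moves.} Suppose that $f^s$ is known on a disk $B$ with center $z$. A \emph{move of level $j$} does the following.
\begin{itemize}
\item[(1)] Choose $x'\in\mathcal N$ with $d(x',z_s)\le\eta\rho_L\omega(z_s)$.
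\item[(2)] Test whether $f^s(B)$ lies well inside $B_j(x')$. The test must pass if $f^s(B)$ is within $e^{-\eta}\rho_j\omega(x')$ of $x'$. It may pass only if $f^s(B)$ is within $e^{-\eta/2}\rho_j\omega(x')$ of $x'$.
\item[(3)] If the test passes and the jump $(x',j)$ exists, compose with it, replacing $s$ by $s+\tau$. Otherwise the move fails.
\end{itemize}

\noindent{\bf Level $0$.} The jump $(x,0)$ has $\tau=1$. We create it whenever $d(x,C_f)\ge\omega(x)/3$, and only if $d(x,C_f)\ge\omega(x)/4$. By (F1), $f$ is then injective on $B_0(x)$.

\medskip\noindent{\bf Level $j\ge1$.} Start with $s=0$ and the disk $B$ of radius $e^\eta\rho_j\omega(x)$ around $x$. Make moves of level $j-1$. After each move:
\begin{itemize}
\item stop if $s\ge2^j$ or $A_s(x)\ge e^{3\eta}$;
\item continue if $s<2^j$ and $A_s(x)\le e^{2\eta}$;
\item in the remaining case do either.
\end{itemize}
On stopping, set $\tau=s$. Then $\tau\le2(2^j-1)$, and $f^\tau$ is injective on $B$, being a composition of injective maps. If a move fails, or if more than
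$$M=\lceil CL^2\log\tfrac1\eps\rceil$$
moves are needed, with $C$ a large constant, the jump is not created.

\begin{Lm}\label{exist}
Let $j<k$. Suppose that $B_j(x)$ contains a $(\Lambda,2^{j+1}-1)$-regular point $y$. Then the jump $(x,j)$ exists, and for all $w\in B_j(x)$:
\begin{itemize}
\item[a)] $A_u(w)\le e^{4j\eta}$ for $0\le u<\tau$;
\item[b)] $\tau\ge2^j$ or $A_\tau(w)\ge e^\eta$.
\end{itemize}
\end{Lm}

\begin{proof}
For $j=0$ we have $d(y,C_f)\ge c/\Lambda$, which is much larger than $\eps$. So the jump exists, and a), b) are trivial.

Let $j\ge1$. Suppose that the construction has reached time $s$, and that a) holds for $u<s$. Since $e^{4j\eta}<2$, Lemma \ref{forward} applies to $y$ with $t=s$ and $r=\omega(y)$, and its disk contains $B$. If we stop now, then $s\ge2^j$ or $A_s(x)\ge e^{2\eta}$, and b) follows.

If we continue, then $s<2^j$ and $A_s(x)\le e^{3\eta}$. Hence $A_s\le e^{4\eta}$ on $B$. Also $f^s(B)$ lies within
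$$e^{\eta/4}D_s(x)\,e^\eta\rho_j\omega(x)\le e^{5\eta}\rho_j\omega(x_s)$$
of $x_s$. So it lies within $e^{7\eta}\rho_j\omega(x')=e^{-3\eta}\rho_{j-1}\omega(x')$ of $x'$, and the test passes. The point $y_s\in B_{j-1}(x')$ is $(\Lambda,2^j-1)$-regular. By induction the jump $(x',j-1)$ exists, and during it
$$A_{s+u}(w)=A_s(w)A_u(w_s)\le e^{4\eta}e^{4(j-1)\eta}.$$
This extends a) up to the next value of $s$.

It remains to count the moves. At most two of them take time $2^{j-1}$ or more. By b), each of the others multiplies $A_s(y)$ by at least $e^\eta$. By regularity $\eps^2\le A_s(y)\le\eps^{-2}$ throughout. So at most $C\eta^{-1}\log\frac1\eps$ of the short moves occur in a row.
\end{proof}

\noindent{\bf Rounding.} Every map that we store sends a disk into a disk of radius less than $\frac1{10}$. Move dyadic centers of both disks to $0$ by rotations, which have Gaussian rational coefficients. The map becomes a holomorphic function bounded by $1$. A \emph{table} for it is a polynomial approximating this function.

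A function bounded by $1$ on a disk is approximated within $2^{-p}$, on the disk smaller by the factor $1-\beta$, by its Taylor polynomial of degree $O(\beta^{-1}(p+\log\frac1\beta))$. The coefficients can be computed from Cauchy's formula, and the maximum on the smaller disk by sampling its boundary. For a disk of radius $r$, both take time polynomial in $p$, $1/\beta$ and $\log\frac1r$.

In each move we shrink $B$ by the factor $e^{-\eta/M}$ and replace the composition by such a Taylor polynomial. After $M$ moves $B$ still contains $B_j(x)$. Shrinking $B$ does not affect the proof of Lemma \ref{exist}.

The test (2) leaves a margin of width at least $\eps^2$. By Cauchy's estimate a move therefore multiplies the existing error by at most $\eps^{-3}$. So the errors $e_j$ of the tables of level $j$ satisfy
$$e_j\le\eps^{-4M}(e_{j-1}+2^{-p}).$$
With $p=n+CLM\log\frac1\eps$, all errors are below $2^{-n}$ and far below the tolerances of the tests. Thus all jumps are constructed in polynomial time. Every jump that is created has a correct table, whether or not any point is regular.

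\subsection{The algorithm.}
Given $\Lambda$ and $L$, put
$$\Lambda_k=\Lambda T^{10(L-k)},\qquad\eps=(\Lambda_0T)^{-4}.$$
Then $\log\frac1\eps=O(\log\Lambda+L^2)$.

\begin{Prop}\label{machine}
There is an oracle TM whose input is a dyadic disk $U_r(z)$ and integers $\Lambda$, $L$, $n$ and $1\le N\le2^L$. It stops in time polynomial in $L$, $\log\Lambda$, $n$ and the lengths of $z$ and $r$. It either fails or returns a table for $f^N$ on $U_r(z)$ with error at most $2^{-n}$. Moreover:
\begin{itemize}
\item[1)] if it does not fail, then $f^N$ is injective on $U_r(z)$;
\item[2)] it does not fail if $U_r(z)$ contains a $(\Lambda,N)$-regular point $y$ with
\begin{equation}\label{e3}
rD_t(y)\le\frac{\rho_0}{100}\max\{d(y_t,P_f),\eps\}\qquad(0\le t<N).
\end{equation}
\end{itemize}
\end{Prop}

\begin{proof}
Suppose first that we have a $(\Lambda_k,k)$-adequate set $X$, all of whose points are within $\eps$ of $P_f$. Then $\omega\ge\max\{d(\cdot,P_f),\eps\}$. Construct the jumps for $X$. For $N\le2^k$ run the following subprogram, starting from $s=0$ and $B=U_{e^\eta r}(z)$:
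\begin{quote}
{\bf for} $j=k-1,\ldots,0$: {\bf while} $N-s\ge2^{j+1}-1$, make a move of level $j$.
\end{quote}
The subprogram fails if a move fails or if more than $M$ moves are needed. Otherwise it ends with $s=N$, and 1) holds.

Let $y\in U_r(z)$ be $(\Lambda_k,N)$-regular and satisfy (\ref{e3}). Apply Lemma \ref{forward} with $r/\rho_0$ in place of $r$. It shows that $f^s(B)$ lies within $3rD_s(y)\le0.03\rho_0\omega(y_s)$ of $y_s$. So every test passes. A move of level $j$ is made only when $y_s$ is $(\Lambda_k,2^{j+1}-1)$-regular, so by Lemma \ref{exist} the jump exists.

When level $j$ begins, $N-s<2^{j+2}$. Hence at most four moves of this level take time $2^j$ or more. As before, at most $C\eta^{-1}\log\frac1\eps$ of the others occur in a row. So the total is at most $M$, and the subprogram succeeds.

It remains to construct the sets $X$. Let $X_1$ consist of $\eps$-approximations to the critical points and critical values. It is $(\Lambda_1,1)$-adequate. Given $X_k$, take for each $c\in C_f$ a dyadic disk of radius at most $\rho_0\eps/(100\Lambda_0)$, and comparable to it, containing $f(c)$. Run the subprogram on it with $N=2^k-1$. Whenever it succeeds, add the resulting $\eps$-approximation of $f^{2^k}(c)$ to $X_k$. Call the new set $X_{k+1}$.

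The subprogram succeeds if $f(c)$ is $(\Lambda_k,2^k-1)$-regular, and $\Lambda_k=\Lambda_{k+1}T^{10}$. So $X_{k+1}$ is $(\Lambda_{k+1},k+1)$-adequate. Its points are within $\eps$ of $P_f$, and there are $O(k)$ of them. Finally, run the subprogram on the input, using $X_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{long}]
Take $\Lambda=4^m$, the least admissible $L$ with $2^L\ge N$, and a dyadic $r$ slightly below $\rho_0\eps/(100\Lambda)$. Then (\ref{e3}) holds for $y=z$. A table with $n+O(\log\frac1r)$ correct digits gives both the value and the derivative at $z$.
\end{proof}

\section{A criterion for poly-time computability.}
In this section we prove Theorem \ref{criterion}. We may assume that $J_f\ne\hat\C$.

\subsection{Preparatory steps and non-uniform information.}\label{prep}
Let $Q$ be the closure of the union of the critical orbits in the Fatou set. Choose an open set $W\supset Q$ whose closure lies in the attracting basins and satisfies $f(\overline W)\subset W$. If there are no attracting cycles, both sets are empty. Note that $P_f\subset J_f\cup Q$.

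The non-uniform information consists of:
\begin{itemize}
\item[{\bf N1.}] a finite union $W'\supset\overline W$ of open dyadic disks, and a dyadic $b>0$ with $d(W',J_f)>b$;
\item[{\bf N2.}] bounds for the constants depending on $f$, including those in (B) and (R), and whether $f$ has a rotation domain.
\end{itemize}

\begin{Lm}\label{fatou}
Let $d(w,J_f)\ge\delta$, and let $t_0\le\infty$ be the first time when $w_t\in W$. Then:
\begin{itemize}
\item[1)] $w$ is $(1/\delta^*,N)$-regular for every $N\le t_0$;
\item[2)] $d(w_t,P_f)\ge c\delta D_t(w)$ for $t<t_0$;
\item[3)] if $f$ has no rotation domains, then $t_0\le1/\delta^*$.
\end{itemize}
\end{Lm}

\begin{proof}
The Julia set is uniformly perfect \cite{MR}. So the hyperbolic density of the Fatou set is comparable to $1/d(\cdot,J_f)$ \cite{BP}. The Schwarz--Pick theorem gives
\begin{equation}\label{e4}
D_t(w)\le C\,\frac{d(w_t,J_f)}{d(w,J_f)}\qquad(t\ge0).
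\end{equation}
For $t<t_0$, the disk of radius $c\,d(w_t,J_f)$ around $w_t$ misses $J_f\cup Q$. This and (\ref{e4}) give 2). The inverse branch taking $w_t$ to $w$ is univalent on that disk and omits $J_f$. By (K), the reverse of (\ref{e4}) holds for $t<t_0$, with another constant. Now (B) gives 1), the last step being covered by (F1).

In case 3), Sullivan's theorem and the classification of Fatou components \cite{M} show that $t_0<\infty$. Let $\gamma>0$ be the hyperbolic distance from $f(\overline W)$ to the complement of $W$. If $u+2\le v\le t_0$, then $f^{t_0+1-v}$ maps $w_v$ into $f(W)$ and $w_u$ outside $W$. So $w_u$ and $w_v$ are at hyperbolic distance at least $\gamma$. By (B) they are at spherical distance at least $\delta^*$. Comparing areas gives 3).
\end{proof}

\subsection{The algorithm.}
Let $n$ be large and $\delta=2^{-n-3}$. Put $L=n^{C}$ and $\Lambda=2^{L}$ for a large integer $C$. Let $r$ be a dyadic number comparable to $c\delta L^{-3}$, with $c$ small. Then $r\ge\delta^2$. We describe a subprogram which, for a dyadic point $w$,
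\begin{itemize}
\item answers ``far'' if $d(w,J_f)\ge\delta$;
\item answers ``far'' only if $U_{r/2}(w)$ misses $J_f$.
\end{itemize}

Call a time $N\ge1$ \emph{undecided} if the machine of Proposition \ref{machine} succeeds on $U_r(w)$ and the computed value of $w_N$ is outside $W'$. We use a precision for which this implies $w_N\notin W$. The time $0$ also counts as undecided.
\begin{itemize}
\item[(1)] If $w\in W'$, answer ``far''.
\item[(2)] If the time $2^L$ is undecided, answer ``far'' if $f$ has a rotation domain and ``near'' if it has none.
\item[(3)] Otherwise find by bisection an undecided time $N<2^L$ such that $N+1$ is not undecided.
\item[(4)] Answer ``far'' if the machine succeeds for $N+1$ and its table confirms that $f^{N+1}(U_{r/2}(w))$ lies within $b/2$ of $W'$. Otherwise answer ``near''.
\end{itemize}

The answer ``far'' is correct in steps (1) and (4). In step (2), the map $f^{2^L}$ is injective on $U_r(w)$. If $U_{r/2}(w)$ contained a point of $J_f$, this would contradict (R), provided $C$ is large.

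Now let $d(w,J_f)\ge\delta$. By parts 1) and 2) of Lemma \ref{fatou}, the machine succeeds for all $N\le\min\{t_0,2^L\}$. Every undecided time is less than $t_0$. By part 3), step (2) cannot answer ``near''. In step (4) we have $N+1\le t_0$, so the machine succeeds and the computed point lies in $W'$. By (\ref{e4}), the set $f^{N+1}(U_{r/2}(w))$ has diameter at most $Cr/\delta$, which is much less than $b$. So the answer is ``far''.

Finally, given $z$, cover the closed disk $\overline{U_{2\delta}(z)}$ by $O(L^6)$ disks $U_{r/2}(w)$ with $w\in U_{3\delta}(z)$. Output $0$ if every answer is ``far'', and $1$ otherwise. This output is correct and takes $O(L^7)$ calls to the machine. Theorem \ref{criterion} is proved.

\section{Quadratic Siegel polynomials.}
Fix $\theta\in\Theta$. In this section distances are Euclidean.

\subsection{Preparatory steps: the Blaschke model.}
Let
$$F(z)=e^{2\pi i\tau}z^2\frac{z-3}{1-3z},$$
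where $\tau$ is chosen so that the homeomorphism $F|_\T$ of the unit circle has rotation number $\theta$. The critical points of $F$ are $0$, $\infty$ and the double critical point $1$. The map $F|_\T$ is conjugate to the rotation, and we let $\mu$ be its invariant probability measure.

We use the following results of Petersen and Zakeri \cite{PZ}, which hold whenever $\log a_k=O(\sqrt k)$.
\begin{itemize}
\item[(P1)] A homeomorphism $\varphi$ of $\C$ maps $\D$ onto $\Delta$ and conjugates $F$ on $\{|z|\ge1\}$ to $P_\theta$.
\item[(P2)] The map $\varphi$ is a David homeomorphism. On $\D$ its Beltrami coefficient is that of Yoccoz's extension $H$ of the circle conjugacy. On the iterated preimages of $\D$ outside $\D$, called drops, it is the pullback of that coefficient. Elsewhere it is zero.
\item[(P3)] The disk $\D$ is tiled by cells. Those of generation at least $k$ have total area $O(\sigma^k)$ for some $\sigma<1$. On a cell of generation $k$ the dilatation of $H$ is $O(1+\log^2a_{k+1})$ \cite[Section 6]{PZ}.
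\item[(P4)] For some $\alpha>0$, the total area of a set $S\subset\D$ and of its preimages in the drops is $O(\mathrm{area}(S)^\alpha)$ \cite[Theorem B]{PZ}.
\end{itemize}

\begin{Lm}\label{holder}
On bounded sets, both $\varphi$ and $\varphi^{-1}$ send points at distance at least $\delta$ to points at distance at least $\delta^*$.
\end{Lm}

\begin{proof}
Let $K$ be the dilatation of $\varphi$. By (P2)--(P4) and $a_k=O(k^C)$, the set $\{K>C\log^2(k+2)\}$ has area $O(\sigma^{\alpha k})$. Taking $k$ to be a large multiple of $j$, we get
\begin{equation}\label{e5}
\int_{U_{2^{-j}}(x)}K\le C4^{-j}\log^2(j+2)
\end{equation}
for every $x$ and $j\ge0$.

The map $\varphi$ is a locally uniform limit of quasiconformal maps with dilatation at most $K$ \cite{Da}. So it suffices to prove uniform estimates for those maps, which we again denote by $\varphi$. If a metric $\varrho$ gives length at least $1$ to every curve of a family, then the image family has modulus at most $\int K\varrho^2$.

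Apply this to the curves crossing the annulus $\{2^{-i-1}<|z-x|<2^{-i}\}$. By (\ref{e5}), the image annulus has modulus at least $c/\log^2(i+2)$. Adding the moduli, we see that $|x-x'|\le2^{-j}$ implies
$$|\varphi(x)-\varphi(x')|\le C\exp\big(-cj/\log^2(j+2)\big).$$

Conversely, let $|x-x'|=r\asymp2^{-j}$ and $\epsilon=|\varphi(x)-\varphi(x')|$. The circles around $\varphi(x)$ with radii between $\epsilon$ and a small constant $c$ form a family of modulus $\frac1{2\pi}\log(c/\epsilon)$. Their preimages lie in $U_1(x)$ and surround $x$ and $x'$. So they have length at least $1$ in the metric $\varrho=1/(|z-x|+r)$. By (\ref{e5}), $\log(c/\epsilon)\le Cj\log^2(j+2)$.
\end{proof}

Put $\ell_k=|q_k\theta-p_k|$. The first $q_k+q_{k+1}$ points of the orbit of $1$ cut $\T$ into \emph{atoms of level $k$}, each of $\mu$-measure $\ell_k$ or $\ell_{k+1}$. The real a priori bounds of Herman and \'Swi\c atek say that adjacent atoms have comparable lengths, uniformly in $k$; see \cite[Section 3]{dFdM}.

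For $x\in\T$, let $I_k(x)$ be the arc extending $\mu$-measure $2\ell_k$ on each side of $x$, or the whole circle if $4\ell_k\ge1$. Let $r_k(x)$ be its length. Note that
$$F(I_k(x))=I_k(F(x)).$$
Each half of $I_k(x)$ contains an atom and meets boundedly many. So its length is comparable to that of the atom containing $x$. Each atom of level $k$ consists of at least two atoms of level $k+2$, and of at most $a_{k+2}+1$ atoms of level $k+1$. Hence, for some $\sigma<1$:
\begin{itemize}
\item[(A1)] both halves of $I_k(x)$ have length at least $c\,r_k(x)$;
\item[(A2)] $r_k(x')\le C(r_k(x)+|x-x'|)$;
\item[(A3)] $r_{k+i}(x)\le C\sigma^ir_k(x)$ and $r_{k+1}(x)\ge C^{-a_{k+2}}r_k(x)$.
\end{itemize}

\subsection{Orbits near the circle.}
Put $\Omega=\{1<|z|<\infty\}$, $V=\{1<|z|<1.1\}$ and $y(z)=|z|-1$. In this subsection $z_t=F^t(z)$. The \emph{level} $k(z)$ of $z\in V$ is the least $k$ such that $r_k(z/|z|)\le y(z)$. By (A3),
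\begin{equation}\label{e6}
k(z)\le C\log\frac1{y(z)},\qquad y(z)\ge C^{-(a_1+\cdots+a_{k(z)+1})}.
\end{equation}

The map $F:\Omega\cap F^{-1}(\Omega)\to\Omega$ is a covering. Let $E(z)>1$ be the norm of its derivative in the hyperbolic metric of $\Omega$. This expansion has been used for Siegel maps by Petersen \cite{Pe} and McMullen \cite{McM}. For $z,F(z)\in V$,
$$E(z)\asymp|z-1|^2\,y(z)/y(F(z)).$$

We need a standard consequence of the Schwarz--Pick theorem, obtained by comparison with the punctured disk:
\begin{itemize}
\item[(S)] removing from a hyperbolic surface a point at distance $h$ from $z$ multiplies the density at $z$ by at least $1+ce^{-2h}$.
\end{itemize}
The segment $(1,3]$ is mapped by $F$ into $\D$. For small $\beta$ define
$$V_\beta=\{z\in V:\ y(z)<\beta|z-1|\}.$$
A point of $V\setminus V_\beta$ is at bounded hyperbolic distance from the segment. Any $z\in V$ is at distance at most $\log\frac1{y(z)}+C$ from it. So (S) gives
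\begin{equation}\label{e7}
E(z)\ge\lambda(\beta)>1\ \text{ outside }V_\beta,\qquad E(z)\ge1+c\,y(z)^2\ \text{ in }V.
\end{equation}

If $z\in V_\beta$, then $F$ has bounded distortion on $U_{c|z-1|}(z)$, and this disk contains $z/|z|$. It follows that $E(z)\le C$. It also follows that the branch of $F^{-1}$ taking $F(z)$ to $z$ is defined on the disk
\begin{equation}\label{e8}
U_{c\,y(F(z))/\beta}(F(z)),
\end{equation}
that it maps the arc of $\T$ in this disk into $\T$, and that the disk does not contain $F(1)$. These constants do not depend on $\beta$.

Our aim is to show that an orbit cannot descend through many levels without being expanded.

\begin{Lm}\label{step}
If $z,F(z)\in V$, then $k(F(z))\le k(z)+C+C\log E(z)$.
\end{Lm}

\begin{proof}
Let $x=z/|z|$ and $k=k(z)$. The arc $I_k(x)$ lies in $U_{2y(z)}(z)$, where $|F'|\le C|z-1|^2$. So both $r_k(F(x))$ and $|F(z)-F(x)|$ are at most $C|z-1|^2y(z)\le CE(z)y(F(z))$. By (A2), the same bound holds for $r_k$ at the point $F(z)/|F(z)|$. Now apply (A3).
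\end{proof}

\begin{Lm}\label{run}
There is a constant $C_0$ such that for every $A$ there is $\beta>0$ with the following property. Suppose that $z_0,\ldots,z_{t-1}\in V_\beta$ and $z_t\in V$, that $k=k(z_t)\ge C_0$, and that $a_i\le A$ for $|i-k|\le C_0$. Then $k(z_0)\ge k-C_0$.
\end{Lm}

\begin{proof}
Put $x=z_t/|z_t|$ and $y=y(z_t)$, so that $r_k(x)\le y<r_{k-1}(x)$. Let $B$ be the disk of radius $100\,r_{k-1}(x)$ around $x$. It is small if $C_0$ is large. By (A1) and (A3), $B\cap\T\subset I_{k-C_1}(x)$ for a constant $C_1$, and we take $C_0\ge C_1$. Let $x^i$ be the $i$-th preimage of $x$ on $\T$.

We claim that for $0\le i\le t$ there is a univalent branch $g_i$ of $F^{-i}$ on $B$ with $g_i(x)=x^i$ and $g_i(z_t)=z_{t-i}$. Assume this for some $i$. Then $g_i(B)\cap\T=g_i(B\cap\T)$. Put $\gamma=|g_i'(x)|$. Koebe's theorem gives, with absolute constants,
\begin{equation}\label{e9}
\begin{gathered}
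y(z_{t-i})\asymp|z_{t-i}-x^i|\asymp\gamma y,\\
r_k(x^i)\asymp\gamma r_k(x),\qquad r_{k-1}(x^i)\asymp\gamma r_{k-1}(x).
\end{gathered}
\end{equation}
By (A3) and the bound on the $a_i$, we have
$$r_{k-C_1}(x^i)\le C(A)\,r_k(x^i)\le C'(A)\,y(z_{t-i}).$$

Let $i<t$. If $\beta$ is small in terms of $A$, the disk (\ref{e8}) for $z=z_{t-i-1}$ therefore contains both $g_i(B)\cap\T$ and $g_i(U_{2y}(x))$. In particular $F(1)\notin g_i(B)$. So the simply connected domain $g_i(B)$ contains no critical value of $F$, and it carries a branch of $F^{-1}$ taking $x^i$ to $x^{i+1}$. This branch agrees near $x^i$ with the branch on (\ref{e8}), hence on all of $g_i(U_{2y}(x))$. So it takes $z_{t-i}$ to $z_{t-i-1}$, and the claim follows.

Put $k'=k(z_0)$. By (A2) and (\ref{e9}) with $i=t$,
$$r_{k'}(x^t)\le Cy(z_0)\le C\,r_{k-1}(x^t).$$
By (A3), $k'\ge k-C$ with $C$ independent of $A$. Take $C_0\ge C$.
\end{proof}

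\begin{Prop}\label{model}
Suppose that $z_0,\ldots,z_t\in V$ and that $F^u(U_\delta(z_0))\subset\Omega$ for $0\le u\le t$. Then $y(z_t)\ge\delta^*$ and $t\le1/\delta^*$.
\end{Prop}

\begin{proof}
By the Schwarz--Pick theorem,
\begin{equation}\label{e10}
E(z_0)\cdots E(z_{t-1})\le C/\delta.
\end{equation}
By Lemma \ref{step}, a step starting in $V_\beta$ raises the level by at most a constant $C_2$, independent of $\beta$.

Call $k$ \emph{good} if $k\ge C_0+C_2$ and $a_i\le A$ whenever $|i-k|\le C_0+C_2$. We have $\sum_{i\le k}\log a_i\le\log q_k=O(k)$. So we can fix $A$ such that, for all large $k$, at least half of the integers in $[1,k]$ are good. Let $G(k)$ be the number of good integers in $[1,k]$, and take $\beta$ from Lemma \ref{run}.

Consider a stretch $z_u,\ldots,z_v$ with $z_u,\ldots,z_{v-1}\in V_\beta$. Let $k\le k(z_v)$ be good. If the level falls below $k$ as we go backward from $z_v$, it first does so at a value in $[k-C_2,k)$. Lemma \ref{run} applies from that point, and gives $k(z_u)\ge k-C_2-C_0$. Therefore $G(k(z_v))\le G(k(z_u))+C$.

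By (\ref{e7}) and Lemma \ref{step}, a step starting at a point $z\notin V_\beta$ raises $G$ by at most $C\log E(z)$. By (\ref{e7}) and (\ref{e10}) there are at most $C\log\frac1\delta$ such steps. They separate the stretches considered above. Since $y(z_0)\ge\delta$, adding up and using (\ref{e6}) gives
$$G(k(z_t))\le k(z_0)+C\log\tfrac1\delta\le C\log\tfrac1\delta.$$
Hence $k(z_t)\le C\log\frac1\delta$. Now (\ref{e6}) and $a_k=O(k^C)$ give $y(z_t)\ge\delta^*$.

The same bound holds at all earlier times. So each factor in (\ref{e10}) is at least $1+\delta^*$ by (\ref{e7}), and $t\le1/\delta^*$.
\end{proof}

\subsection{Estimates for the polynomial.}
\begin{Prop}\label{poly}
Let $P=P_\theta$. There is a neighborhood $V'$ of $\partial\Delta$ such that the following holds.
\begin{itemize}
\item[1)] If $w,P(w),\ldots,P^t(w)\in V'$ and the sets $P^u(U_\delta(w))$, $0\le u\le t$, miss $\overline\Delta$, then $d(P^t(w),\Delta)\ge\delta^*$ and $t\le1/\delta^*$.
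\item[2)] If $w\in\Delta$ and $d(w,\partial\Delta)\ge\delta$, then $d(P^t(w),\partial\Delta)\ge\delta^*$ for all $t$.
\item[3)] Every disk of radius $\delta$ centered on $\partial\Delta$ contains a point of $\partial\Delta$ that is mapped to the critical point in at most $1/\delta^*$ steps.
\end{itemize}
\end{Prop}

\begin{proof}
Part 1) follows from Proposition \ref{model}, (P1) and Lemma \ref{holder}.

For 2), let $\psi:\D\to\Delta$ be a linearizing map. Its boundary values are $\varphi\circ h$, where $h$ conjugates the rotation to $F|_\T$. We have $\ell_k\ge1/(2q_{k+1})\ge e^{-Ck}$ and $r_k\le C\sigma^k$, so $h$ is H\"older continuous. Let $w=\psi(\zeta)$ and $s=1-|\zeta|$. By the Poisson formula, $d(w,\partial\Delta)$ is at most $C\sqrt s$ plus the oscillation of $\varphi\circ h$ on an arc of length $\sqrt s$. By Lemma \ref{holder}, $s\ge\delta^*$. The value of $s$ is constant along the orbit, and Koebe's theorem gives $d(P^t(w),\partial\Delta)\ge cs^2$.

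For 3), Lemma \ref{holder} and (A3) show that the disk contains an arc $\varphi(I_k(x))$ with $k\le(\log\frac1\delta)^C$. The first $q_k+q_{k+1}$ preimages of $1$ on $\T$ leave gaps of $\mu$-measure at most $\ell_k$. So one of them lies in $I_k(x)$. Finally, $q_k+q_{k+1}\le e^{Ck}$.
\end{proof}

\section{Maps with rotation domains.}
Let $f$ satisfy the assumptions of Theorem \ref{main}. If it has no rotation domains, it is hyperbolic and the theorem is known \cite{Bra04,Ret05}. Otherwise let $Y$ be the union of the closures of the rotation domains. Its boundary consists of finitely many Jordan curves. They are pairwise disjoint, because every orbit on such a curve is dense in it. Let $Q$ and $W$ be as in Subsection \ref{prep}.

\begin{Lm}\label{global}
Suppose that the sets $f^u(U_\delta(z))$, $0\le u\le t$, miss $Y$, and that $z_t\notin W$. Then $D_t(z)\ge\delta^*$. If also $z\in J_f$, then $t\le1/\delta^*$.
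\end{Lm}

\begin{proof}
The compact set $Y\cup Q$ is forward invariant and contains the critical points. Let $O$ be its complement. Then $f:f^{-1}(O)\to O$ is a covering, so $f$ does not contract the hyperbolic metric of $O$. Outside $W$ the density of this metric is comparable to $1/d(\cdot,Y)$. Hence
\begin{equation}\label{e11}
D_u(z)\ge c\,d(z_u,Y)\qquad(0\le u\le t).
\end{equation}

The maps $f^u$ omit $Y$ on $U_\delta(z)$, so their derivatives on $U_{\delta/2}(z)$ are at most $C/\delta$. Fix a small $b>0$, and put $B=U_{c\delta}(z)$ with $c$ so small that all sets $f^u(B)$ have diameter less than $b$. These sets lie in $O$.

Call $u$ \emph{distant} if $d(z_u,Y)\ge b$, and \emph{close} otherwise. At a distant time the inverse branch taking $z_u$ to $z$ is univalent on a disk of definite size. By (\ref{e11}) and (K), $f^u(B)$ then contains a disk of radius $c\delta$ around $z_u$.

During a run of consecutive close times, the orbit follows one cycle of boundary curves, say of period $s$. Let $v$ belong to the run, and let $u$ be the first time of the run with $u\equiv v\pmod s$. Then $u$ comes at most $s$ steps after a distant time or after time $0$. By (F2), $f^u(B)$ contains a disk of radius $\delta^C$ around $z_u$.

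The images of this disk under $f^{0},f^s,\ldots,f^{v-u}$ miss $Y$ and stay within $2b$ of one curve $\Gamma$. For small $b$, the conjugacy with $P_\theta$ is defined on them and maps them into $V'$. This conjugacy and its inverse are H\"older continuous. So Proposition \ref{poly}, 1) gives
$$d(z_v,Y)\ge\delta^*,\qquad v-u\le1/\delta^*.$$
With (\ref{e11}) this proves the first claim. It also shows that every run has length at most $1/\delta^*$.

Now let $z\in J_f$. The set $O$ has finitely many components. Choose $k$ such that each component meeting $J_f$ also meets $f^{-k}(Y)$. By (S) and compactness, $f^k$ expands the hyperbolic metric of $O$ by a factor $\lambda>1$ at $z_u$ whenever $u\le t-k$ is distant. Since $f^t(B)\subset O$, the total expansion is at most $C/\delta$. So there are at most $C\log\frac1\delta$ distant times, and $t\le1/\delta^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
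We check the two conditions of Theorem \ref{criterion}.

\emph{Condition} (B). Let $d(z,J_f)\ge\delta$, and let $t_0$ be the first time when $z_t\in Y\cup W$. For $t<t_0$, the set $f^t(U_\delta(z))$ lies in a Fatou component that is not a rotation domain, so it misses $Y$. Lemma \ref{global} and (\ref{e4}) give
$$d(z_t,J_f)\ge c\delta D_t(z)\ge\delta^*.$$
By (F2), a bound of this form persists for any bounded number of further steps.

If $z_{t_0}\in W$, the orbit remains in $W$ and we are done. Otherwise it remains in a cycle of rotation domains, of period $s$. Suppose that $z_t$, $t\ge t_0$, is very close to a boundary curve. Then the whole invariant circle through $z_t$ lies in the domain of the conjugacy with $P_\theta$. This circle contains a point $z_u$ with $t_0\le u<t_0+s$. Proposition \ref{poly}, 2) now gives $d(z_t,J_f)\ge\delta^*$.

\emph{Condition} (R). Let $x\in J_f$, and let $f^N$ be injective on $U_\delta(x)$. Let $t$ be the first time when $f^t(U_{\delta/4}(x))$ meets $Y$. By Lemma \ref{global}, $t\le1/\delta^*$, so we may assume that $t\le N$. The set $f^t(U_{\delta/4}(x))$ is connected and meets both $J_f$ and $Y$. So it contains a point $f^t(x')\in\partial Y$ with $x'\in U_{\delta/4}(x)$.

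We claim that $f^t(U_\delta(x))$ contains a disk of radius $\delta^*$ around $f^t(x')$. This is clear for $t=0$. For $t\ge1$, the map $f^{t-1}$ is univalent on $U_\delta(x)$ and omits $C_f$, and $D_{t-1}(x)\ge\delta^*$ by Lemma \ref{global}. The claim follows from (K) and (F2).

By Proposition \ref{poly}, 3), some point of this disk reaches a critical point of $f$ in at most $1/\delta^*$ steps. Hence $N\le1/\delta^*$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
In case 1), let $s$ be the period. By renormalization theory (\cite{DH}; see also \cite{PZ}), a quadratic-like restriction of $f^s$ around the critical point is hybrid equivalent to $P_\theta$. So one disk of the cycle is bounded by a curve $\Gamma$ of quadratic type $\theta$ through the critical point.

The other disks are bounded by the curves $f^i(\Gamma)$, $0<i<s$, which are disjoint from $\Gamma$. The map $f^{s-i}$ is injective on $f^i(\Gamma)$ and has no critical points there. So it is conformal on a neighborhood of this curve, and $f^i(\Gamma)$ is of quadratic type $\theta$ as well. There are no other rotation domains, and $\infty$ is superattracting. Theorem \ref{main} applies.

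In case 2), $f|_\T$ is an analytic diffeomorphism and $\theta$ is Diophantine. By Herman's theorem \cite{H} it is analytically linearizable, so $\T$ lies in a Herman ring. We use the surgery of Ghys \cite{Gh}. Extend the linearizing map quasiconformally to $\D$, and replace $f$ on $\D$ by the corresponding conjugate of the rotation. The new map is a topological polynomial of degree two. It preserves a Beltrami differential of bounded dilatation, so it is quasiconformally conjugate to $P_\theta$.

Thus the outer boundary of the ring is of quadratic type $\theta$ and contains a critical point. By the symmetry $z\mapsto1/\bar z$, the same is true of the inner boundary. The remaining critical points $0$ and $\infty$ are fixed. The boundary of any rotation domain lies in $P_f$ \cite{M}, so there are no other rotation domains. Theorem \ref{main} applies again.
\end{proof}

\end{document}
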